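# Fully extended $r$-spin TQFTs at chain level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carqueville and Szegedy classified fully extended $r$-spin TQFTs valued in a 2-category by pairs of a fully dualisable object and a trivialisation of the $r$-th power of its Serre automorphism. Starting from Lurie's cobordism hypothesis, we study this classification for $(\infty,2)$-categories. For general targets it fails, for every $r$. For $\mathbb Z$-graded or $\mathbb Z_2$-graded dg categories in characteristic zero we prove that every such pair comes from a TQFT, and that the remaining freedom is an unconstrained sequence of Hochschild cohomology classes. We deduce the analogous classification for many other tangential structures, including all compact Lie structure groups with infinite image in $\mathrm O_2$.

## 1 Introduction and summary

For each $r\geqslant1$ the rotation group $\mathrm{SO}_2$ has a connected $r$-fold cover $\mathrm{Spin}_2^r$. An $r$-spin structure on a surface lifts its structure group to this cover. More generally, any map of spaces $X\to B\mathrm O_2$ defines a tangential structure, and with it a notion of fully extended 2-dimensional topological quantum field theory (TQFT).

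When the target is a symmetric monoidal 2-category, such theories have short algebraic descriptions. The oriented and framed cases are treated in [SP1, HV] and [Ps], and further structure groups in [MS]. Carqueville and Szegedy [CS] proved that $r$-spin TQFTs correspond to pairs $(\alpha,\theta)$, where $\alpha$ is fully dualisable and $\theta\colon S_\alpha^r\cong1_\alpha$ trivialises the $r$-th power of the Serre automorphism.

The targets that arise in geometry are $(\infty,2)$-categories $\mathcal B$. Passing to the homotopy 2-category $h_2\mathcal B$ discards the operations defined by families of surfaces. For $\mathcal B$ itself, the cobordism hypothesis [Lu, GP] identifies $r$-spin TQFTs with homotopy fixed points of $\mathrm{Spin}_2^r$. The trivialisation $\theta$ is only the first of infinitely many layers of such a fixed point. The higher layers meet obstructions in the groups $\pi_1,\pi_3,\pi_5,\dots$ of $\operatorname{Aut}(1_\alpha)$, and the cobordism hypothesis does not say whether these vanish.

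For $r=1$ and dg categories, this is the problem of lifting a weak Calabi–Yau structure to a strong one. Such a lift is known to exist when the Hodge-to-de Rham spectral sequence degenerates [KS, AT], which Kaledin proved in the $\mathbb Z$-graded case [Ka].

### $r$-spin TQFTs at chain level

Let $\mathcal T^r(\alpha)$ be the space of $r$-spin TQFTs valued in $\mathcal B$ whose value on the point is identified with $\alpha$. For an isomorphism $\theta\colon S_\alpha^r\cong 1_\alpha$ in $h_2\mathcal B$, let $\mathcal T^r(\alpha,\theta)$ be the subspace of theories that induce $\theta$. We first reduce the problem to one circle action (Theorem 3.3).

**Theorem A.** Let $\mathcal B$ be any symmetric monoidal $(\infty,2)$-category. If $r$ acts invertibly on $\pi_i\operatorname{Aut}(1_\alpha)$ for all $i\geqslant1$, then $\mathcal T^r(\alpha,\theta)$ is the space of homotopy fixed points of a circle action on the identity component of $\operatorname{Aut}(1_\alpha)$.

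For a 2-category this component is a point, and we recover the classification of [CS]. Our main results concern the $(\infty,2)$-category $\mathrm{DG}$ of $\mathbb Z$-graded or of $\mathbb Z_2$-graded dg categories over a field of characteristic zero. Its fully dualisable objects are the saturated, i.e. smooth and proper, categories. For this target every $\theta$ occurs (Theorem 3.4).

**Theorem B.** For every $r\geqslant1$ and every saturated $\alpha\in\mathrm{DG}$,
$$
\mathcal T^r(\alpha)\;\simeq\;\{\theta\colon S_\alpha^r\cong1_\alpha\}\times\operatorname{Map}\Big(\mathbb{CP}^\infty,\ \prod_{i\geqslant1}K\big(\mathrm{HH}^{-i}(\alpha),i\big)\Big).
$$
Thus $r$-spin TQFTs with value $\alpha$ are classified by an arbitrary trivialisation $\theta$ together with arbitrary classes $c_j\in\mathrm{HH}^{-2j}(\alpha)$, $j\geqslant1$.

### Other tangential structures

Using Theorem B for all $r$ at once, we show that the higher Postnikov invariants of the space of TQFTs vanish on finite-monodromy covers. This gives the following (Theorem 3.5).

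**Theorem C.** Let $X\to B\mathrm O_2$ be a tangential structure such that $X$ is connected, $\pi_1X$ is finite, and $\pi_2X\to\pi_2B\mathrm O_2$ is non-zero. Then every $X$-structured TQFT valued in $h_2\mathrm{DG}$ lifts to $\mathrm{DG}$. If $\alpha$ is its value on the point, its lifts are classified by
$$\prod_{i\geqslant1}H^{i+2}\big(X;\mathrm{HH}^{-i}(\alpha)\big).$$

This covers $X=BG$ for every compact Lie group $G\to\mathrm O_2$ with infinite image. Examples are unoriented, pin and $\mathrm{spin}^c$ theories, with or without a compact group of internal symmetries.

The proofs need Hodge-to-de Rham degeneration also in the $\mathbb Z_2$-graded case. We know of no reference for this (it is recorded as a conjecture in [Az, Conj. 15]), so Section 2.2 includes a proof.

### Examples

In Section 4 we apply Theorem B to fractional Calabi–Yau categories and to Landau–Ginzburg models. We also show that existence of lifts fails for general targets (for every $r$), that it fails for dg categories in characteristic 2, and that the condition on $\pi_2$ in Theorem C cannot be omitted.

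### What is not treated in this paper

Unlike [CS], we take the cobordism hypothesis as input, in the form stated in Theorem 3.1. Its proof is sketched in detail in [Lu], and a full treatment is the subject of the preprint [GP]. Section 2 uses only the 1-dimensional case [Ha]. The classifications in Theorems B and C depend on choices. We do not know whether Theorem C holds for infinite $\pi_1X$, beyond the case of finite monodromy in Theorem 3.5.

## 2 Circle spaces of dg categories

In this section we show that rotations act trivially on the Hochschild homology of a saturated dg category, also in the presence of a finite cyclic twist.

### 2.1 Conventions

We grade homologically. For a commutative ring $\Lambda$, let $\Lambda[\beta^{\pm1}]$ be the dg algebra with $|\beta|=2$ and zero differential. Its modules are the $\mathbb Z_2$-graded complexes. Let $\Bbbk$ be a field of characteristic zero, and let $R$ be $\Bbbk$ or $\Bbbk[\beta^{\pm1}]$.

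The objects of $\mathrm{DG}$ are the derived $\infty$-categories of small dg categories over $R$. Its 1-morphisms are colimit-preserving $R$-linear functors, that is, bimodules. Its 2-morphisms are natural transformations. We write
$$\mathrm{HH}(\alpha)=\operatorname{tr}(1_\alpha),\qquad \mathrm{HH}^{-i}(\alpha)=\pi_i\operatorname{End}(1_\alpha).$$

Put $\mathbb T_r=\mathbb R/r\mathbb Z=\mathrm{Spin}_2^r$ and $\mathbb T=\mathbb T_1$. The kernel of $\mathbb T_r\to\mathbb T$ is the cyclic group $\mathbb Z_r$. The group $\mathbb T$ acts on $\mathrm{HH}(\alpha)$, because this is the value on the circle of a 1-dimensional TQFT. A saturated category is the module category of an algebra, and its 1-dimensional TQFT is factorisation homology [Sc]. Hence the action is the usual one on the cyclic bar construction [AMR].

**Lemma 2.1.** Let $V$ be an $R$-module with a circle action. The action is trivial in each of the following cases:

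1. The map $\pi_*V^{h\mathbb T}\to\pi_*V$ is surjective.
2. There is an equivariant map $V\to V'$, injective on $\pi_*$, to a module with trivial action.

*Proof.* The ring $\pi_*R$ is a graded field. In case 1, lifts of a basis of $\pi_*V$ define an equivariant equivalence from a sum of shifts of $R$ to $V$. In case 2, let $V_0$ be the underlying module of $V$ with the trivial action, and choose an $R$-linear retraction $V'\to V_0$. It is equivariant because both actions are trivial. The composite $V\to V'\to V_0$ is an equivariant equivalence. ∎

### 2.2 Degeneration

**Theorem 2.2.** If $\alpha\in\mathrm{DG}$ is saturated, then $\mathbb T$ acts trivially on $\mathrm{HH}(\alpha)$.

For $R=\Bbbk$ this is [Ka, Thm. 5.4]. For $R=\Bbbk[\beta^{\pm1}]$ we use the cyclotomic Frobenius as Mathew does in [Ma]. His bound on degrees is not available here. We replace it by a comparison with the generic fibre, in the spirit of Faltings' deduction of degeneration from the Hodge–Tate decomposition [Fa].

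We use three facts. For the first two see [NS] and [Ma, Sect. 2], and for the third see [BMS, Constr. 11.5].

- THH is a symmetric monoidal functor from small idempotent complete stable $\infty$-categories to cyclotomic spectra. Over an $E_\infty$-ring $P$ one has $\mathrm{HH}(\alpha)=\mathrm{THH}(\alpha)\otimes_{\mathrm{THH}(P)}P$. Saturated categories are the dualisable small $P$-linear categories, so their THH is perfect over $\mathrm{THH}(P)$.
- For a prime $\ell$, one has $\pi_*\mathrm{THH}(\mathbb F_\ell)=\mathbb F_\ell[\sigma]$ with $|\sigma|=2$ (Bökstedt).
- Let $\mu_\ell\subset\mathbb T$ be the subgroup of order $\ell$, and let $\mathbb S[z]=\Sigma^\infty_+\mathbb N$. The composite $\mathrm{THH}(\mathbb S[z])\to\mathrm{THH}(\mathbb S[z])^{t\mu_\ell}\to\mathbb S[z]^{t\mu_\ell}$ factors, as an $E_\infty$-map, through the augmentation to $\mathbb S[z]$.

Fix $\ell$ and put $P=\mathbb Z_{(\ell)}[\beta^{\pm1}]$ and $P^t=P^{t\mu_\ell}$. Let $u$ generate $H^2(B\mathbb T;\mathbb Z)$ and set $v=\beta u$. Then $\pi_0P^{h\mathbb T}=\mathbb Z_{(\ell)}[[v]]$, and $P^t=P^{h\mathbb T}[v^{-1}]/\ell$ has as its homotopy the graded field $\mathbb F_\ell((v))[\beta^{\pm1}]$. The Frobenius followed by the augmentation is an $E_\infty$-map $\varphi\colon\mathrm{THH}(P)\to P^t$. Dimensions over graded fields count basis elements of both parities.

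**Lemma 2.3.** Every perfect $\mathrm{THH}(P)$-module $M$ satisfies
$$\dim\pi_*(M\otimes_\varphi P^t)\ \geqslant\ \dim\pi_*(M\otimes_{\mathrm{THH}(P)}P_{\mathbb Q}),$$
where the second base change is along the augmentation.

*Proof.* Call the right-hand side $h$.

*Step 1: a ring through which both base changes factor.* Map $\mathbb S[z]$ to $\mathbb Z_{(\ell)}$ by $z\mapsto\ell$, and put
$$A_0=\mathrm{THH}(\mathbb Z_{(\ell)}/\mathbb S[z]),\qquad A=\mathrm{THH}(P/\mathbb S[z])=\mathrm{THH}(P)\otimes_{\mathrm{THH}(\mathbb Z_{(\ell)})}A_0 .$$
The ring $A_0$ is connective with finitely generated homotopy groups over $\mathbb Z_{(\ell)}$, and $A_0/\ell=\mathrm{THH}(\mathbb F_\ell)$. Hence $\pi_*A_0=\mathbb Z_{(\ell)}[\sigma]$.

The connective ring $\mathrm{THH}(\mathbb Z_{(\ell)}[\beta]/\mathbb S[z])$ reduces modulo $\sigma$ to the Hochschild homology of $\mathbb Z_{(\ell)}[\beta]$. The latter has the basis $\beta^n,\beta^n\varepsilon$ with $n\geqslant 0$, where $\varepsilon=d\beta$ has degree 3. These classes lift, since $\varepsilon$ is obtained from $\beta$ by the circle action. By connectivity the lifts form a basis over $A_0$. Inverting $\beta$ gives
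$$\pi_*A=\Pi\oplus\Pi\varepsilon,\qquad\Pi=\mathbb Z_{(\ell)}[\sigma,\beta^{\pm1}].$$

By the third fact above, $\varphi$ extends to an $E_\infty$-map $A\to P^t$. Since $\mathrm{THH}(\mathbb Z_{(\ell)})_{\mathbb Q}=\mathbb Q$, the augmentation extends to an $E_\infty$-map $A\to Q:=P_{\mathbb Q}\otimes_{\mathbb Q}(A_0)_{\mathbb Q}$, and $\pi_*Q=\Pi_{\mathbb Q}$.

*Step 2: removing $\varepsilon$.* We construct $A$-modules $N_j$, obtained from $N_0=A$ by attaching even cells, such that $\pi_*N_j=\Pi\cdot1\oplus\Pi e_j$ with $e_j$ odd. Suppose $N_j$ is given. Since $Q$ has even homotopy, the unit $A\to Q$ extends over $N_j$. This extension is injective on $\Pi\cdot1$ and kills the even class $\varepsilon e_j$, so $\varepsilon e_j=0$. On homotopy, the map $e_j\colon\Sigma^{|e_j|}A\to N_j$ therefore has image $\Pi e_j$ and kernel a shift of $\Pi\varepsilon$. Its cofibre $N_{j+1}$ has the required form.

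The colimit $N$ has $\pi_*N=\Pi$. By evenness, the units of $Q$ and $P^t$ extend over $N$, and $N_{\mathbb Q}\simeq Q$. Put $L=M\otimes_{\mathrm{THH}(P)}N$. Then $\pi_*L$ is finitely generated over $\Pi$, because $M$ is perfect. Its rank is $h$, because $L_{\mathbb Q}\simeq(M\otimes_{\mathrm{THH}(P)}P_{\mathbb Q})\otimes_{\mathbb Q}(A_0)_{\mathbb Q}$.

*Step 3: semicontinuity.* The kernel $\mathfrak p$ of $\mathbb Z_{(\ell)}[\sigma/\beta]\to\pi_0P^t$ is a prime containing $\ell$. So it is $(\ell)$, or $(\ell,f)$ with $f$ irreducible modulo $\ell$. Accordingly, let $\bar N$ be the localisation at $\mathfrak p$ of $N/\ell$ or of $N/(\ell,f)$, and define $\bar L$ in the same way. Then $\pi_*\bar N$ is the graded residue field $F$ at $\mathfrak p$.

The map $N\to P^t$ extends over $\bar N$. Multiplying it by a basis of $\pi_*P^t$ over $F$ exhibits $P^t$ as a direct sum of copies of the $A$-module $\bar N$. Hence $\pi_*\bar L$ is an $F$-vector space, and
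$$\pi_*(M\otimes_\varphi P^t)=\pi_*\bar L\otimes_F\pi_*P^t.$$
The finitely generated $\Pi/\ell$-module $\pi_*(L/\ell)$ contains $(\pi_*L)/\ell$, so its rank is at least $h$. This settles the case $\mathfrak p=(\ell)$. In the other case $\pi_*\bar L$ contains $\pi_*(L/\ell)/f$, whose dimension is at least that rank. ∎

Let $\alpha$ be saturated over $\Lambda[\beta^{\pm1}]$, and suppose that the $\mathbb Z_2$-graded $\Lambda$-module $H=\pi_*\mathrm{HH}(\alpha)$ is free of finite rank. By homological perturbation, $\mathrm{HH}(\alpha)^{h\mathbb T}$ is computed by a complex
$$\big(H[[v]],D\big),\qquad D\in v\operatorname{End}_\Lambda(H)[[v]].\tag{2.1}$$
Such a model is compatible with base change in $\Lambda$.

**Lemma 2.4.** If $\Lambda=\mathbb Z_{(\ell)}$, then $D\equiv0$ modulo $\ell$.

*Proof.* Put $V=\mathrm{HH}(\alpha)$ and $W=V^{h\mathbb T}$. By (2.1), $\pi_*W$ is finitely generated over the regular ring $\mathbb Z_{(\ell)}[[v]][\beta^{\pm1}]$. So $W$ is perfect over $P^{h\mathbb T}$. The equivariant map $W\otimes_{P^{h\mathbb T}}P\to V$ is an equivalence, as both sides are $W/v$. Thus $V$ lies in the thick subcategory generated by $P$ with the trivial action.

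It follows that $V^{t\mu_\ell}=W\otimes_{P^{h\mathbb T}}P^t$ is computed by $(H\otimes\mathbb F_\ell((v)),D)$. It also follows that $\alpha\mapsto\mathrm{HH}(\alpha)^{t\mu_\ell}$ is symmetric monoidal on saturated categories with free Hochschild homology. This class is closed under tensor products and duals.

The Frobenius defines a monoidal natural transformation
$$\mathrm{THH}(\alpha)\otimes_\varphi P^t\to\mathrm{HH}(\alpha)^{t\mu_\ell}.$$
A monoidal transformation between symmetric monoidal functors is invertible on dualisable objects [AMN, Prop. 4.6]. By Lemma 2.3, the homology of $(H\otimes\mathbb F_\ell((v)),D)$ therefore has dimension at least $\operatorname{rank}H$. So its differential vanishes. ∎

*Proof of Theorem 2.2 for $R=\Bbbk[\beta^{\pm1}]$.* The category $\alpha$ descends to a saturated category over $\Lambda[\beta^{\pm1}]$ for a finitely generated subring $\Lambda\subset\Bbbk$, as in [To]. Indeed, small idempotent complete stable categories form a compactly generated $\infty$-category, in which the unit and tensor products of compact objects are compact. So a dualisable module and its duality data descend along a filtered colimit of base rings.

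After localising $\Lambda$ we may assume that $H$ is free. By Lemma 2.1 it suffices to show that $D=0$. Suppose not, and invert in $\Lambda$ a non-zero matrix entry $c$ of a coefficient of $D$. The Nullstellensatz gives a homomorphism $\Lambda\to\mathcal O[1/m]$, where $\mathcal O$ is the ring of integers of a number field. Choose a prime $\ell$ dividing neither $m$ nor the discriminant.

The ring $\mathcal O_{(\ell)}$ is finite étale over $\mathbb Z_{(\ell)}$. So the base change of our category to $\mathcal O_{(\ell)}[\beta^{\pm1}]$ is also saturated over $P$, with the same Hochschild homology and circle action. Lemma 2.4 now says that the unit $c$ lies in $\ell\mathcal O_{(\ell)}$, a contradiction. ∎

### 2.3 Twisted circle spaces

Let $\mathcal B$ be a symmetric monoidal $(\infty,2)$-category. Let $\mathcal D$ be the $\infty$-category of its dualisable objects and of those 1-morphisms that have right adjoints. By [HSS, Sect. 2], the trace is a $\mathbb T$-invariant functor
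$$\operatorname{tr}\colon\operatorname{Fun}(S^1,\mathcal D)\to\mathcal B(\mathbb 1,\mathbb 1).\tag{2.2}$$
On underlying groupoids it evaluates 1-dimensional oriented TQFTs on circles.

Let $\rho\colon B\mathbb Z_r\to\mathcal D$ be an action of $\mathbb Z_r$ on $\alpha$, and let $g\in\mathbb Z_r$ be the holonomy of the covering $\mathbb T_r\to\mathbb T$. The component of $g$ in the free loop space $LB\mathbb Z_r$ has homotopy $\mathbb T$-orbits $B\mathbb T_r$. Hence $\mathbb T_r$ acts on the *twisted circle space*
$$C_\rho=\operatorname{tr}\big(\rho(g)\big),$$
by rotating the covering.

**Proposition 2.5.** If $\alpha\in\mathrm{DG}$ is saturated, then $\mathbb T_r$ acts trivially on $C_\rho$.

*Proof.* We embed $C_\rho$ as a twisted sector of the orbifold, as one does for crossed products [GJ]. Let $\delta$ be the category of $\mathbb Z_r$-equivariant objects in $\alpha$, which is both the limit and the colimit of $\rho$. The forgetful functor $U\colon\delta\to\alpha$ has the induction functor $I$ as a two-sided adjoint. We have $UI=\bigoplus_{h\in\mathbb Z_r}\rho(h)$, and $1_\delta$ is a retract of $IU$ because $r$ is invertible.

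The objects $Ix$ with $x$ compact generate $\delta$, and the modules $\operatorname{Hom}(Ix,Iy)=\bigoplus_h\operatorname{Hom}(x,\rho(h)y)$ are perfect. So $\delta$ is proper. The functor $F\mapsto IFU$ on endofunctors has the colimit-preserving right adjoint $F'\mapsto UF'I$, so it preserves compact objects. Since $1_\alpha$ is compact, so are $IU$ and its retract $1_\delta$. Thus $\delta$ is saturated.

Apply (2.2) to the colimit cocone of $\rho$. This gives a $\mathbb T_r$-equivariant map
$$\operatorname{tr}(I)\colon C_\rho\to\mathrm{HH}(\delta),$$
where $\mathbb T_r$ acts on the target through $\mathbb T$. Likewise $U$ is a morphism $(\delta,1_\delta)\to(\alpha,\rho(g))$ in $\operatorname{Fun}(S^1,\mathcal D)$. The composite isomorphism $UI\rho(g)\simeq UI\simeq\rho(g)UI$ permutes the summands by conjugation with $g$, hence preserves each of them. So the endomorphism $UI$ of $(\alpha,\rho(g))$ is the direct sum of its automorphisms $\rho(h)$.

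The map induced on traces is built from units and counits of adjunctions, so it is additive for direct sums. Each $\operatorname{tr}(\rho(h))$ is the monodromy of $C_\rho$ along a loop in the simply connected space $B\mathbb T_r$, and is therefore homotopic to the identity. Thus $\operatorname{tr}(U)\operatorname{tr}(I)\simeq r$, and $\operatorname{tr}(I)$ is injective on homotopy groups. Now apply Theorem 2.2 and Lemma 2.1. ∎

## 3 Fully extended $r$-spin TQFTs

In this section we prove Theorems A, B and C. Section 3.1 recalls the cobordism hypothesis, Section 3.2 treats $r$-spin structures, and Section 3.3 deduces the general case from them.

### 3.1 The cobordism hypothesis

Let $\mathcal B$ be a symmetric monoidal $(\infty,2)$-category, and let $\mathcal X=(\mathcal B^{\mathrm{fd}})^\times$ be its space of fully dualisable objects. For $\alpha\in\mathcal X$, the left adjoint of the evaluation is the coevaluation twisted by $S_\alpha^{-1}$. So for every automorphism $F$ of $\alpha$ we have
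$$\operatorname{Map}\big(1_{\mathbb 1},\operatorname{tr}(F)\big)\simeq\operatorname{Map}(S_\alpha^{-1},F).\tag{3.1}$$
A 2-morphism on the left is *non-degenerate* if it corresponds to an isomorphism. Equivalently, it is the unit of an adjunction between the two halves of the circle.

**Theorem 3.1** ([Lu, Thms. 2.4.6, 2.4.18, 3.1.8 and Sect. 4.2]). The group $\mathrm O_2$ acts on $\mathcal X$, naturally in $\mathcal B$. The $\mathrm{SO}_2$-orbit of $\alpha$ is the loop $S_\alpha$, up to the choice of direction. Put $\mathcal M=\mathcal X_{h\mathrm O_2}$. For every $\zeta\colon X\to B\mathrm O_2$, the space of $X$-structured fully extended TQFTs valued in $\mathcal B$ is naturally equivalent to each of the following:

1. the space of lifts $X\to\mathcal M$ of $\zeta$;
2. the space of pairs $(\mathcal Z_0,\eta)$, where $\mathcal Z_0$ is a 1-dimensional TQFT valued in $\mathcal B^{\mathrm{fd}}$ whose tangential structure is the unit circle bundle of $\zeta$, and $\eta$ is a family of non-degenerate 2-morphisms $1_{\mathbb 1}\to\mathcal Z_0(S(\zeta_x))$ parametrised by $x\in X$.

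Description 2 also follows from description 1 and the 1-dimensional case. Indeed, both spaces are then limits over $x\in X$ of their values for $X=\{x\}$. For a point, description 2 consists of $\alpha$, an automorphism $F$ and an isomorphism $S_\alpha^{-1}\simeq F$, so it gives $\mathcal X$.

For $X=B\mathbb T_r$ the unit circle bundle is $B\mathbb Z_r$, and its fibres are oriented. So $\mathcal Z_0$ is the same as a map $\rho\colon B\mathbb Z_r\to\mathcal X$, and the family $\mathcal Z_0(S(\zeta_x))$ is $C_\rho$. Let $E_\rho\subset\operatorname{Map}(1_{\mathbb 1},C_\rho)$ be the union of the non-degenerate components. Then
$$\{r\text{-spin TQFTs}\}\simeq\big\{(\rho,\eta)\ \big|\ \rho\colon B\mathbb Z_r\to\mathcal X,\ \eta\in E_\rho^{h\mathbb T_r}\big\}.\tag{3.2}$$

For $2\leqslant n\leqslant\infty$, let $h_n\mathcal B$ be obtained from $\mathcal B$ by truncating the spaces of 2-morphisms to $(n-2)$-types. A subscript $n$ will refer to this target. Full dualisability is detected in $h_2\mathcal B$, so $\mathcal X_n=\tau_{\leqslant n}\mathcal X$. Since $B\mathrm O_2$ is a 2-type, also $\mathcal M_n=\tau_{\leqslant n}\mathcal M$, and
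$$\pi_{i+2}(\mathcal M,\alpha)=\pi_{i+2}(\mathcal X,\alpha)=\pi_i\operatorname{Aut}(1_\alpha)\qquad(i\geqslant1).\tag{3.3}$$

The next lemma is the classification of [CS] in the present language.

**Lemma 3.2.** The space $\mathcal T_2^r(\alpha)$ is the discrete set of isomorphisms $S_\alpha^r\cong1_\alpha$ in $h_2\mathcal B$.

*Proof.* It is the space of pointed lifts of $B\mathbb T_r\to B\mathrm O_2$ to $\mathcal M_2$. The space $B\mathbb T_r=\mathbb{CP}^\infty$ is obtained from $S^2$ by attaching cells of dimension at least 4, and the fibre $\mathcal X_2$ is a 2-type. So we may restrict to $S^2$. There a pointed lift is a nullhomotopy of the $r$-fold orbit of $\alpha$. ∎

We write $\mathcal T^r_n(\alpha,\theta)$ for the fibre of $\mathcal T_n^r(\alpha)\to\mathcal T_2^r(\alpha)$ over $\theta$, and we omit the subscript $n=\infty$.

### 3.2 Classification of $r$-spin TQFTs

**Theorem 3.3.** Let $\theta\colon S_\alpha^r\cong1_\alpha$ in $h_2\mathcal B$, and suppose that $r$ acts invertibly on $\pi_i\operatorname{Aut}(1_\alpha)$ for $i\geqslant1$. Then there are an action $\rho$ of $\mathbb Z_r$ on $\alpha$ and a component $E_\theta$ of $E_\rho$ such that, compatibly for all $2\leqslant n\leqslant\infty$,
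$$\mathcal T_n^r(\alpha,\theta)\simeq(\tau_{\leqslant n-2}E_\theta)^{h\mathbb T_r}.$$
The space $E_\theta$ is equivalent to the identity component of $\operatorname{Aut}(1_\alpha)$.

*Proof.* By Lemma 3.2 and (3.2), $\theta$ determines a pointed map $\bar\rho\colon B\mathbb Z_r\to\mathcal X_2$ and an element $\bar\eta$ of the set $E_{\bar\rho}$. By (3.1) we have $\bar\rho(g)\cong S_\alpha^{-1}$. This loop is the track of a self-homotopy of the identity of $\mathcal X$. It therefore acts trivially on all the groups $\pi_i(\mathcal X,\alpha)$.

Consider the pointed lifts of $\bar\rho$ through the Postnikov tower of $\mathcal X$. The obstructions to their existence and uniqueness lie in the groups $H^*(B\mathbb Z_r,\mathrm{pt};\pi_i\mathcal X)$ with $i\geqslant3$. The coefficients are constant, and $r$ is invertible on them by (3.3). So all these groups vanish. Hence for every $n$ the space of pointed lifts of $\bar\rho$ to $\mathcal X_n$ is contractible. Let $\rho$ be the lift to $\mathcal X$.

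For the target $h_n\mathcal B$, the space of non-degenerate 2-morphisms into $C_\rho$ is $\tau_{\leqslant n-2}E_\rho$. In particular $E_{\bar\rho}=\pi_0E_\rho$, so $\bar\eta$ selects a component $E_\theta$. By (3.2), a point of $\mathcal T_n^r(\alpha,\theta)$ is a pointed lift of $\bar\rho$ together with a homotopy fixed point in the component $\bar\eta$. The first datum is a contractible choice, which proves the equivalence. The last assertion follows from (3.1). ∎

**Theorem 3.4.** Let $\alpha\in\mathrm{DG}$ be saturated, and let $\theta\colon S_\alpha^r\cong1_\alpha$ be any isomorphism in $h_2\mathrm{DG}$. Then
$$\mathcal T^r(\alpha,\theta)\simeq\operatorname{Map}\Big(\mathbb{CP}^\infty,\ \prod_{i\geqslant1}K\big(\mathrm{HH}^{-i}(\alpha),i\big)\Big).$$
In particular this space is non-empty, with set of components $\prod_{j\geqslant1}\mathrm{HH}^{-2j}(\alpha)$. For every $n\geqslant2$, the map $\mathcal T^r(\alpha,\theta)\to\mathcal T_n^r(\alpha,\theta)$ has a section.

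*Proof.* The groups $\mathrm{HH}^{-i}(\alpha)$ are rational, so Theorem 3.3 applies. The space $E_\theta$ is a component of $\Omega^\infty C_\rho$, and $C_\rho\simeq\operatorname{End}(1_\alpha)$ by the adjunction underlying (3.1). Hence $E_\theta\simeq\prod_{i\geqslant1}K(\mathrm{HH}^{-i}(\alpha),i)$.

By Proposition 2.5, $\mathbb T_r$ acts trivially on $E_\theta$. So $\mathcal T_n^r(\alpha,\theta)\simeq\operatorname{Map}(\mathbb{CP}^\infty,\tau_{\leqslant n-2}E_\theta)$ for all $n$. The projection $E_\theta\to\tau_{\leqslant n-2}E_\theta$ has a section, which gives the last claim. ∎

### 3.3 Other tangential structures

Now let $\mathcal B=\mathrm{DG}$, and let $X\to B\mathrm O_2$ be a pointed map with $X$ connected. By Theorem 3.1, an $X$-structured TQFT valued in $h_2\mathrm{DG}$ is a lift $\bar{\mathcal Z}\colon X\to\mathcal M_2$. Let $\alpha$ be its value on the point. Its *monodromy group* is the image of $\pi_1X$ in $\pi_1(\mathcal M,\alpha)$. Through (3.3), the groups $\mathrm{HH}^{-i}(\alpha)$ with $i\geqslant 1$ form local systems on $X$.

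**Theorem 3.5.** Suppose that $S_\alpha$ has finite order and that $\bar{\mathcal Z}$ has finite monodromy group. Then $\bar{\mathcal Z}$ lifts to a TQFT valued in $\mathrm{DG}$. The space of lifts is a product of Eilenberg–Mac Lane spaces, with
$$\pi_m\cong\prod_{i\geqslant1}H^{i+2-m}\big(X;\mathrm{HH}^{-i}(\alpha)\big)\qquad(m\geqslant0).$$

This implies Theorem C. Indeed, the boundary map $\pi_2B\mathrm O_2\to\pi_1(\mathcal X,\alpha)$ sends a generator to $S_\alpha$, and it vanishes on the image of $\pi_2X$. So $S_\alpha$ has finite order whenever this image is non-zero.

The proof rests on the following lemma. It is a homotopical relative of the Bogomolov–Tian–Todorov theorem, which is likewise derived from a degeneration statement in [KKP].

**Lemma 3.6.** Suppose that $S_\alpha$ has finite order, and let $\widetilde{\mathcal M}$ be the universal cover of the component of $\alpha$ in $\mathcal M$. Then all Postnikov invariants of $\widetilde{\mathcal M}$ vanish.

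*Proof.* Put $\Theta=\pi_2(\mathcal M,\alpha)$, and call the map $\Theta\to\pi_2B\mathrm O_2=\mathbb Z$ the degree. By assumption there is an element $\theta_0$ of positive degree. The space of pointed maps $\mathbb{CP}^\infty\to B\mathrm O_2$ is the discrete set $\mathbb Z$. So by Lemma 3.2, the elements $\theta\in\Theta$ of degree $r>0$ are the trivialisations of $S_\alpha^r$. Moreover, $\mathcal T_n^r(\alpha,\theta)$ is the space of all pointed maps $\mathbb{CP}^\infty\to\widetilde{\mathcal M}_n$ that induce $\theta$ on $\pi_2$.

Write $\pi_i=\pi_i(\mathcal M,\alpha)$. Assume inductively that
$$\widetilde{\mathcal M}_n\simeq K(\Theta,2)\times Y,\qquad Y=\prod_{3\leqslant i\leqslant n}K(\pi_i,i).$$
This holds for $n=2$. Let $\kappa\in H^{n+2}(\widetilde{\mathcal M}_n;\pi_{n+1})$ be the next Postnikov invariant. For each $\theta$ of degree $r>0$, define
$$f_\theta\colon\mathbb{CP}^\infty\times\Omega^2Y\to K(\Theta,2)\times Y$$
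as follows. Its first component is the map $\mathbb{CP}^\infty\to K(\Theta,2)$ given by $\theta$. Its second component is the map $\mathbb{CP}^\infty\wedge\Omega^2Y\to Y$ that represents multiplication by the generator $u\in H^2(\mathbb{CP}^\infty)$.

The adjoint of $f_\theta$ is a map $\Omega^2Y\to\mathcal T_n^r(\alpha,\theta)$. By the last claim of Theorem 3.4, it lifts to $\mathcal T^r(\alpha,\theta)$. Hence $f_\theta$ lifts to $\widetilde{\mathcal M}$, and $f_\theta^*\kappa=0$.

Since $\pi_{n+1}$ is a rational vector space, it remains to show that the maps $f_\theta$ are jointly surjective on rational homology. The rational homology of $K(\Theta,2)\times Y$ is the free graded commutative algebra on $\Theta_{\mathbb Q}$ in degree 2 and on the $\pi_i$ in degree $i$. That of $\Omega^2Y$ is free on classes $a'$ of degree $i-2$, for $a\in\pi_i$. Let $\gamma_m\in H_{2m}(\mathbb{CP}^\infty)$ be dual to $u^m$.

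On cohomology, $f_\theta^*$ sends a linear form $y$ on $\Theta_{\mathbb Q}$ to $y(\theta)u$. It sends a linear form $x$ on $\pi_i$ to $ux'$, where $x'$ is the corresponding class on $\Omega^2Y$. Dually,
$$(f_\theta)_*\big(\gamma_{p+j}\otimes a_1'\cdots a_j'\big)=\frac{\theta^p}{p!}\,a_1\cdots a_j .$$
So it suffices that the powers $\theta^p$, for $\theta$ of positive degree, span $\operatorname{Sym}^p(\Theta_{\mathbb Q})$.

A linear form that annihilates these powers defines a homogeneous polynomial function $q$ on $\Theta$, which vanishes on all elements of positive degree. For any $\theta\in\Theta$, the polynomial $m\mapsto q(\theta+m\theta_0)$ vanishes for large $m$, hence also for $m=0$. So $q=0$, and the linear form is zero by polarisation.

Therefore $\kappa=0$ and $\widetilde{\mathcal M}_{n+1}\simeq\widetilde{\mathcal M}_n\times K(\pi_{n+1},n+1)$, which completes the induction. ∎

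*Proof of Theorem 3.5.* Let $\Gamma$ be the monodromy group, and let $\mathcal M^\Gamma$ be the connected cover of the component of $\alpha$ with fundamental group $\Gamma$. Then $\bar{\mathcal Z}$ factors through $\mathcal M_2^\Gamma$. Its lifts to $\mathcal M$ are the same as its lifts to $\mathcal M^\Gamma=\mathcal M\times_{\mathcal M_2}\mathcal M_2^\Gamma$.

For $n\geqslant2$, the fibration $\mathcal M_{n+1}^\Gamma\to\mathcal M_n^\Gamma$ is classified by a class in $H^{n+2}(\mathcal M_n^\Gamma;\pi_{n+1})$, with local coefficients. The coefficients are rational and $\Gamma$ is finite. So by the transfer, this group injects into $H^{n+2}(\widetilde{\mathcal M}_n;\pi_{n+1})$, and the class vanishes by Lemma 3.6. The fibration is therefore pulled back from the bundle $K(\pi_{n+1},n+1)_{h\Gamma}\to B\Gamma$.

Passing to the limit over $n$, we see that $\mathcal M^\Gamma\to\mathcal M_2^\Gamma$ is the fibrewise product of the pullbacks of these bundles. By (3.3), the space of lifts is the product over $i\geqslant1$ of the section spaces of the associated $K(\mathrm{HH}^{-i}(\alpha),i+2)$-bundles on $X$. These section spaces are topological abelian groups with the stated homotopy groups. ∎

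## 4 Examples

In this section we first apply Theorem 3.4 with $R=\Bbbk[\beta^{\pm1}]$. We then show that three of our hypotheses cannot be omitted.

### 4.1 Fractional Calabi–Yau categories and Landau–Ginzburg models

**Example 4.1.** Fractional Calabi–Yau categories [Ku] are proposed as a source of $r$-spin TQFTs in [CS, Sect. 1]. Let $\mathcal A$ be a saturated $\mathbb Z$-graded category with $S^q\cong[p]$ as bimodules, where $q\geqslant1$. Let $\alpha=\mathcal A\otimes\Bbbk[\beta^{\pm1}]$ be its periodisation. Since $[2]\cong1_\alpha$, we have $S_\alpha^r\cong1_\alpha$ with $r=q$ if $p$ is even and $r=2q$ if $p$ is odd. By Theorem 3.4, every such trivialisation comes from a fully extended $r$-spin TQFT valued in $\mathrm{DG}$.

This applies to every smooth projective variety of dimension $d$ with $\omega^{\otimes r}$ trivial and $rd$ even. The obstruction groups $\mathrm{HH}^{\mathrm{odd}}(\alpha)$ are often non-zero, for instance for elliptic curves and bielliptic surfaces.

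**Example 4.2.** Let $W\in\Bbbk[[x_1,\dots,x_n]]$ have an isolated singularity. Its category of matrix factorisations is saturated, with $S\cong[n]$ and with Hochschild cohomology $\mathrm{Jac}_W$ in even degree [Dy]. If $rn$ is even, the $r$-spin TQFTs with this value on the point are therefore classified by
$$\mathrm{Jac}_W^\times\times\prod_{j\geqslant1}\mathrm{Jac}_W=\mathrm{Jac}_W[[u]]^\times .$$
The underlying 2-categorical theory retains only the constant term.

### 4.2 Counterexamples

**Proposition 4.3.** For every $r\geqslant1$ there are a symmetric monoidal 3-groupoid $\mathcal B$ and a pair $(\alpha,\theta)$ with $\mathcal T^r(\alpha,\theta)=\varnothing$.

*Proof.* Let $\zeta$ be the plane bundle on $B\mathbb T_r=\mathbb{CP}^\infty$. Its Euler class is $ru$. Let $M_j$ be the Thom spectrum of $\mathbb R^2-\zeta$ over $\mathbb{CP}^j$. For a connective spectrum $Y$, TQFTs with tangential structure $\mathbb{CP}^j$ and values in $\Omega^\infty Y$ are the same as maps $M_j\to Y$; see [Lu, Sect. 2.5] and [SP2].

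Take $Y=\tau_{\leqslant3}M_1$, and let $(\alpha,\theta)$ be the pair given by the truncation map $M_1\to Y$. If this pair came from an $r$-spin TQFT, the map would extend over $M_2$. The attaching map of the 4-cell of $M_2$ would then vanish in $\pi_3Y=\pi_3M_1$, so that $M_2\simeq M_1\vee S^4$. But the mod 2 Thom class $U$ satisfies
$$\mathrm{Sq}^4U=r^2u^2U,\qquad\mathrm{Sq}^2(uU)=(1+r)u^2U.$$
One of these is non-zero, which rules out such a splitting. ∎

**Proposition 4.4.** Over an algebraically closed field $\Bbbk$ of characteristic 2, there are a saturated $\mathbb Z_2$-graded category $\alpha$ and an isomorphism $\theta\colon S_\alpha\cong1_\alpha$ with $\mathcal T^1(\alpha,\theta)=\varnothing$.

*Proof.* A supersingular Enriques surface has trivial canonical bundle, and its Hodge-to-de Rham spectral sequence does not degenerate [Il, II.7.3]. Its dimension does not exceed the characteristic, so it follows that the circle action on its Hochschild homology is non-trivial [AB]. Let $\alpha$ be the periodisation of its derived category. Then $S_\alpha\cong1_\alpha$, and $D\neq0$ in (2.1).

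Over $\Bbbk[[v]]$, the complex (2.1) is a direct sum of a part with zero differential and of pieces $x\mapsto v^my$ with $m\geqslant 1$. It is self-dual, because $\alpha\simeq\alpha^{\mathrm{op}}$. Duality exchanges the pieces with $x$ even and those with $x$ odd. So some piece has $x$ even, and the classes that lift to $\mathrm{HH}(\alpha)^{h\mathbb T}$ form a proper subspace of $\pi_0\mathrm{HH}(\alpha)$.

The non-degenerate classes correspond to the units of the finite-dimensional algebra $\mathrm{HH}^0(\alpha)$, so they span $\pi_0\mathrm{HH}(\alpha)$. Hence one of them does not lift. By (3.2) with $r=1$, it defines the required $\theta$. ∎

**Proposition 4.5.** Theorem 3.5 fails without the assumption on $S_\alpha$, and Theorem C fails without the assumption on $\pi_2$.

*Proof.* Let $X=\mathbb{CP}^\infty$ with the constant map to $B\mathrm O_2$, so that $X$-structured TQFTs are maps $\mathbb{CP}^\infty\to\mathcal X$. Let $\alpha$ be the periodised derived category of $\mathbb P^3$. Its Hochschild cohomology is $H^0(\mathbb P^3,\wedge^*T)[\beta^{\pm1}]$, with the Schouten bracket. In affine coordinates,
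$$w=\partial_x\wedge(\partial_y+x\partial_z)$$
is a global bivector field with $[w,w]\neq0$.

The unit $a=1+\beta w\in\mathrm{HH}^0(\alpha)^\times=\pi_2(\mathcal X,\alpha)$ defines a map $\mathbb{CP}^\infty\to\mathcal X_2$. Suppose it lifts to $\mathcal X$. Taking double loops gives an $E_2$-map $\mathbb Z\to\operatorname{Aut}(1_\alpha)$ with $1\mapsto a$. The bracket $[a,a]$ is then the image of a loop in the discrete space $\mathbb Z$, so it vanishes. But $[a,a]=\beta^2[w,w]\neq0$. ∎
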